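\documentclass[11pt]{article}
\usepackage[margin=2cm,a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\mathfrak{Re}\,}
\newcommand{\im}{\mathfrak{Im}\,}
\newcommand{\OP}{\mathrm{OP}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{On the Spectral Decomposition of the Response\\ in the Weak-Noise Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The response of a diffusion process to forcings can be decomposed over the eigenvalues of its Fokker-Planck operator. We prove that this decomposition survives the limit of vanishing noise, where the invariant measure is in general singular. The reference dynamics can be any Axiom A flow with strong transversality on a closed manifold. The noise can be multiplicative and degenerate, of It\^o or Stratonovich type, provided that H\"ormander's condition holds. We show that the eigenvalues converge, with multiplicities, to the Ruelle-Pollicott resonances. If there is a single attractor, then expectation values, susceptibilities and their modal parts have expansions to all orders, jointly in the forcing amplitude and the noise intensity. Under a mixing condition on the deterministic flow alone, Green functions and correlations are expanded and decomposed uniformly in time, for every smooth observable. Finally, we prove that the weak-noise series of a generic observable has zero radius of convergence unless the physical measure has a smooth density.
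\end{abstract}

\tableofcontents

\section{Introduction}

Response theory describes the statistics of a weakly forced system in terms of the unforced one. When the invariant measure has a smooth density, as for hypoelliptic diffusions, the link is the fluctuation-dissipation theorem \cite{Kubo}. For dissipative chaotic flows the measure is singular, and one uses instead Ruelle's formulas, which are rigorous under uniform hyperbolicity \cite{Ruelle08,BL}. A common way around the singularity is to add a little noise; see \cite{LSMZ} for a recent example. Weak noise is known to select the physical measure \cite{Kifer}. The procedure also requires that it reproduce the response, which was observed at a formal level in \cite{Ruelle99}.

Santos Guti\'errez and Lucarini \cite{SL} wrote the Green function of a stochastic differential equation (SDE) as a finite sum of terms $\alpha_j^{(k)}t^ke^{\lambda_jt}/k!$, where the $\lambda_j$ are eigenvalues of the Fokker-Planck operator. Their result holds at fixed noise, for a quasi-compact semigroup and for observables that have no component outside finitely many modes. They singled out its extension to the small-noise limit and to singular measures as the goal to be reached \cite[Remark 2.2]{SL}. They also derived formally the leading correction that noise induces in the averages and correlations of a chaotic flow, reconciling \cite{Lucarini12} with \cite{Abramov}, and left the convergence of the expansions open.

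The closest rigorous results treat particular pairs of flow and noise. Dyatlov and Zworski \cite{DZ} proved that, for an Anosov flow perturbed by a small Laplacian, the eigenvalues converge to the Ruelle-Pollicott resonances and the spectral projectors are smooth down to zero noise; see \cite{GJ} for a Gevrey refinement. Drouot \cite{Drouot} proved the same for one degenerate noise, the kinetic Brownian motion over a negatively curved manifold, by means of a maximal hypoelliptic estimate adapted to that process. Dang and Rivi\`ere \cite{DR} treated Morse-Smale gradient flows with isotropic noise. For hyperbolic and expanding maps, zero-noise expansions are given in \cite{GL,GM}. The resonances of Axiom A flows with strong transversality were constructed, without noise, by Meddane \cite{Meddane}. We know of no corresponding stability theorem for general H\"ormander noise, even on Anosov flows, nor for general flows in Meddane's class, even with isotropic noise.

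Our first goal is to remove both restrictions at once. In Section~\ref{sec:setting} we prove an estimate for the Fokker-Planck operator that is uniform in the noise intensity $\kappa$. As in \cite{Drouot}, it combines hypoellipticity with the anisotropic spaces of \cite{FRS,FS}. The new observation is that no sharp hypoelliptic estimate is needed. On these spaces the harmful part of the noise is $\kappa$ times an operator of arbitrarily small positive order. It is therefore controlled by any gain of regularity whose cost is a power of $1/\kappa$, and H\"ormander's condition always provides one. Section~\ref{sec:resonances} deduces the stability of the resonances (Theorem~\ref{thm:res}), which contains the scalar eigenvalue convergence results of \cite{DZ,Drouot,DR}.

We then answer the two questions raised in \cite{SL} for this class of systems. Section~\ref{sec:response} shows that the spectral decomposition of the response passes to the deterministic limit, to all orders and for all smooth observables, in the frequency domain (Theorem~\ref{thm:resp}) and in the time domain (Theorem~\ref{thm:time}). Section~\ref{sec:div} shows that away from equilibrium the weak-noise series generically diverges (Theorem~\ref{thm:div}). Section~\ref{sec:concl} discusses the limits of the results, and Appendix~\ref{sec:kohn} proves the subelliptic estimate that we use.

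\section{Fokker-Planck Operators with Weak Noise}\label{sec:setting}

Let $\XXX$ be a closed connected Riemannian manifold of dimension $d$ and unit volume. All vector fields are real and smooth, and we identify them with first order operators. We consider the Stratonovich SDE
\begin{equation}\label{eq:sde}
\dd\xx=\left[\FF(\xx)+\varepsilon\GG(\xx)+\kappa\Gamma_0(\xx)\right]\dd t+\sqrt{\kappa}\sum_{k=1}^p\Gamma_k(\xx)\circ\dd W^k_t,
\end{equation}
where $\varepsilon\in\R$ is the forcing amplitude and $\kappa\geq0$ is the noise intensity. We write $\theta=(\varepsilon,\kappa)$. The Fokker-Planck operator is $\LLL_\theta=\LLL_0+\varepsilon\LLL_1+\kappa\LLL_2$, where
\begin{equation}
\LLL_0^\ast=\FF,\qquad \LLL_1^\ast=\GG,\qquad \LLL_2^\ast=\Gamma_0+\frac12\sum_{k=1}^p\Gamma_k^2 .
\end{equation}
The field $\Gamma_0$ accommodates both readings of the noise. The Stratonovich one is $\Gamma_0=0$. On a flat torus the It\^o one is $\Gamma_0=-\frac12\sum_{k\geq1}(\Gamma_k\cdot\nabla)\Gamma_k$, which gives $\LLL_2^\ast=\frac12\Gamma\Gamma^\top:\nabla^2$.

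Let $\phi_t$ be the flow of $\FF$, and let $\tilde\phi_t(\xx,\xi)=(\phi_t(\xx),(\dd\phi_t(\xx))^{-\top}\xi)$ be its lift to covectors. We assume throughout:
\begin{itemize}
\item[(H1)] If $\xi\neq0$ and $\xi(\FF(\xx))=0$, then $\sup_{t\in\R}|\tilde\phi_t(\xx,\xi)|=\infty$.
\item[(H2)] The fields $\FF,\Gamma_1,\dots,\Gamma_p$ and their iterated brackets span every tangent space.
\end{itemize}
From Section~\ref{sec:response} onwards we also assume:
\begin{itemize}
\item[(H3)] There is a probability measure $\rho_0$ such that $T^{-1}\int_0^T\delta_{\phi_t(\xx)}\dd t\to\rho_0$ weakly as $T\to\infty$, for Lebesgue almost every $\xx$.
\end{itemize}

\begin{remark}
Every Axiom A flow with strong transversality satisfies (H1). Indeed, a covector with bounded orbit annihilates each tangent vector that is contracted to zero in the future or in the past. It thus annihilates the tangent spaces to the strong stable and strong unstable manifolds, and by transversality these span $T_\xx\XXX$ together with $\FF(\xx)$. The condition is the analogue for flows of that of Ma\~n\'e \cite{Mane}. It allows for fixed points, cycles, and fractal attractors and saddles. If such a flow has a single attractor, then (H3) holds and $\rho_0$ is its SRB measure \cite{BR}.
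\end{remark}

We write $\langle\Psi,u\rangle$ for the pairing of a smooth function with a distribution, and $(\cdot,\cdot)$, $\|\cdot\|$ for the product and norm of $L^2$. The norm of the Sobolev space $H^r$ is $\|v\|_r=\|\Lambda^rv\|$, where $\Lambda=(1-\Delta)^{1/2}$, and $\langle z\rangle=(1+|z|^2)^{1/2}$. The pseudodifferential operators with symbols in $S^m_{1,0}$ are denoted by $\OP^m$, and $\OP^{m+}=\bigcap_{\tau>0}\OP^{m+\tau}$. Constants never depend on $\theta$. A function of $\theta$ is called \emph{smooth at zero} if, for every $n$, it is of class $C^n$ on some set $\{|\theta|\leq\theta_n,\ \kappa\geq0\}$ with $\theta_n>0$. Such a function has a Taylor expansion to every order.

\subsection{Function Spaces Adapted to the Flow}

Following \cite{FRS,FS}, we look for a weight on $T^\ast\XXX$ that decreases along the lifted flow. Such weights are built in \cite{Meddane} for Axiom A flows, and in \cite{Bonthonneau} uniformly near an Anosov field. We need the decrease only near $\{\xi(\FF)=0\}$, which permits a short construction from a quadratic form of the kind introduced by Lewowicz \cite{Lewowicz}. For a vector field $V$, let $H_V$ denote the generator of its lifted flow.

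\begin{proposition}\label{prop:escape}
There are $c>0$ and a smooth real function $E$ on $T^\ast\XXX$ with the following properties. For $|\xi|\geq1$ one has $E=\mu\log|\xi|+E_0$, with $\mu$ and $E_0$ homogeneous of degree zero. For all $V$ in a $C^1$ neighbourhood of $\FF$ and all $|\xi|\geq1/c$,
\begin{equation}\label{eq:escape}
H_VE\leq-1\qquad\text{or}\qquad|\xi(V)|\geq c|\xi| .
\end{equation}
\end{proposition}

\begin{proof}
The set $\Sigma=\{\xi(\FF)=0\}$ is closed, conic and invariant. We claim that for some $T>0$,
\begin{equation}\label{eq:convex}
|\tilde\phi_T\zeta|^2+|\tilde\phi_{-T}\zeta|^2>2|\zeta|^2\qquad\text{for all nonzero }\zeta\in\Sigma .
\end{equation}
Otherwise there are $T_n\to\infty$ and unit covectors $\zeta_n\in\Sigma$ with $|\tilde\phi_{\pm T_n}\zeta_n|\leq\sqrt2$. Let $m_n$ be the maximum of $|\tilde\phi_t\zeta_n|$ over $|t|\leq T_n$, attained at $t_n$. If $m_n$ has a bounded subsequence, a limit point of the corresponding $\zeta_n$ has a bounded orbit. If $m_n\to\infty$, then $T_n-|t_n|\to\infty$, because covectors grow at most exponentially. A limit point of $\tilde\phi_{t_n}\zeta_n/m_n$ then has a bounded orbit. Both cases contradict (H1).

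Put $q(\zeta)=\int_0^T(|\tilde\phi_t\zeta|^2-|\tilde\phi_{-t}\zeta|^2)\dd t$. Then $H_\FF q$ is the difference of the two sides of Eq.~\eqref{eq:convex}. By compactness of the unit sphere bundle there is $c>0$ such that, for $V$ close to $\FF$, we have $H_Vq\geq c|\xi|^2$ on the cone $\mathcal{C}=\{|\xi(\FF)|\leq2c|\xi|\}$ and $|\xi(V)|\geq c|\xi|$ outside it. The bounded function $\bar q=q/|\xi|^2$ satisfies $H_V\bar q\geq c-C|\bar q|$ on $\mathcal C$. Hence $H_V\bar q\geq c/2$ on $\mathcal{C}\cap\{|\bar q|\leq2\beta\}$ for a small $\beta>0$.

Take a smooth, odd, nondecreasing $\psi$ with $\psi'>0$ on $[-\beta,\beta]$ and $\psi=1$ on $[2\beta,\infty)$. Take a smooth $w>0$ with $w(y)=|y|$ for $|y|\geq\beta$. Define $E=-\psi(\bar q)\log(w(\bar q)|\xi|^2)$ for $|\xi|\geq1$, and extend it smoothly. On $\mathcal{C}\cap\{|\bar q|\leq\beta\}$ we have $-H_VE\geq c'\log|\xi|-C$ with $c'>0$. On $\mathcal{C}\cap\{|\bar q|\geq\beta\}$ we have, once $|q|\geq1$,
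\[
-H_VE=\psi'(\bar q)(H_V\bar q)\log|q|+|\psi(\bar q)|\frac{H_Vq}{|q|}\geq\frac{c\,\psi(\beta)}{\max|\bar q|}.
\]
It remains to multiply $E$ by a constant and to decrease $c$.
\end{proof}

We use the calculus of variable order of \cite[Appendix A]{FRS}. For $s>0$ it provides an operator $A_s$ with leading symbol $e^{sE}$, invertible on smooth functions and on distributions, whose inverse $A_{-s}$ has leading symbol $e^{-sE}$. The usual composition formula holds, each term being smaller than the preceding one by $\langle\xi\rangle^{-1+\tau}$ for every $\tau>0$. With $A_0=1$, we set
\[
\HHH^{s,r}=A_s^{-1}H^r,\qquad\|u\|_{s,r}=\|Au\|,\qquad A=\Lambda^rA_s .
\]
Smooth functions are dense in $\HHH^{s,r}$, and $H^\ell\subset\HHH^{s,r}\subset H^{-\ell}$ for large $\ell$. For a vector field $Y$ and a smooth function $b$, the composition formula gives
\begin{equation}\label{eq:conj}
AYA^{-1}=Y-\Op(H_YE_{s,r}),\qquad AbA^{-1}=b\qquad\text{modulo }\OP^{-1+},
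\end{equation}
where $E_{s,r}=sE+r\log\langle\xi\rangle$. The symbol $H_YE_{s,r}$ grows logarithmically, so its quantisation belongs to $\OP^{0+}$. In particular, a differential operator of order $j$ is bounded from $\HHH^{s,r}$ to $\HHH^{s,r-j}$.

\subsection{An Estimate Uniform in the Noise}

Let $V=\FF+\varepsilon\GG+\kappa\Gamma_0$. We introduce the skew-adjoint operators $Z_0=V+\frac12\dv V$ and $Z_k=\Gamma_k+\frac12\dv\Gamma_k$ for $k\geq1$. Unmarked sums over $k$ run from $1$ to $p$. By Eq.~\eqref{eq:conj},
\begin{equation}\label{eq:P}
P:=A\LLL_\theta A^{-1}=K+B_0+\kappa\sum_kB_kZ_k+\kappa B,\qquad K=-Z_0+\frac\kappa2\sum_kZ_k^2 .
\end{equation}
Here $B_0$, $B_k$ and $B$ are bounded in $\OP^{0+}$ uniformly in $\theta$, and $B_0=\Op(H_VE_{s,r}-\frac12\dv V)$ modulo $\OP^{-1+}$. The operator $B_0$ carries the damping due to hyperbolicity. The operators $B_k$ and $B$ are unbounded and have no sign, and a degenerate noise does not dominate them directly. We control them through the following inequality, proved in Appendix~\ref{sec:kohn}. There is $\delta\in(0,1]$ such that, for small $\theta$ with $\kappa>0$,
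\begin{equation}\label{eq:kohn}
\|v\|_\delta\leq C\kappa^{-1/2}\left(\|Kv\|+\|v\|\right),\qquad v\in C^\infty .
\end{equation}

\begin{proposition}\label{prop:main}
Let $\gamma\geq0$ and $r\in\R$, and fix $s$ large enough in terms of $\gamma$ and $r$. For small $\theta$, for $\re z\geq-\gamma$ with $\kappa|z|\leq1$, and for every $n\geq1$,
\begin{equation}\label{eq:main}
\|v\|\leq C\|(z-P)v\|+C_n\langle z\rangle^{4n}\|v\|_{-n},\qquad v\in C^\infty .
\end{equation}
The same estimate holds for $P^\ast$.
\end{proposition}

\begin{proof}
Put $f=(z-P)v$ and $\eta=\delta/16$. The first two steps hold for arbitrary $s$ and $r$.

\emph{Step 1: dissipation.} We have $\re(Kv,v)=-\frac\kappa2\sum_k\|Z_kv\|^2$ and $|(B_kZ_kv,v)|\leq\frac14\|Z_kv\|^2+C\|v\|_\eta^2$. Therefore
\begin{equation}\label{eq:energy}
\re(f,v)\geq\frac\kappa4\sum_k\|Z_kv\|^2+\re((z-B_0)v,v)-C\kappa\|v\|_\eta^2 .
\end{equation}
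The operator $\Lambda^\eta P\Lambda^{-\eta}$ is also of the form \eqref{eq:P}. Apply Eq.~\eqref{eq:energy} to it and to $\Lambda^\eta v$, so that the left-hand side becomes $\re(f,\Lambda^{2\eta}v)$. As $[Z_k,\Lambda^\eta]\in\OP^\eta$ and $\re z\geq-\gamma$, we obtain
\begin{equation}\label{eq:energy2}
\kappa\sum_k\|Z_kv\|_\eta^2\leq C\left(\|f\|^2+\|v\|_{2\eta}^2\right).
\end{equation}

\emph{Step 2: hypoellipticity.} Let $\kappa>0$. Equations~\eqref{eq:P} and \eqref{eq:energy2} give $\|Kv\|\leq C(\|f\|+\kappa^{-1}\|v\|+\|v\|_{2\eta})$. We insert this into Eq.~\eqref{eq:kohn}, and absorb the last term using $\|v\|_{2\eta}\leq\|v\|^{1/2}\|v\|_\delta^{1/2}$. This yields
\begin{equation}\label{eq:sub}
\|v\|_\delta\leq C\kappa^{-2}\left(\|f\|+\|v\|\right).
\end{equation}
Since $\|v\|_{2\eta}\leq\|v\|^{7/8}\|v\|_\delta^{1/8}$, it follows that
\begin{equation}\label{eq:small}
\kappa\|v\|_{2\eta}^2\leq C\kappa^{1/2}\left(\|f\|^2+\|v\|^2\right).
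\end{equation}
This inequality is trivially true for $\kappa=0$ as well.

\emph{Step 3: hyperbolicity.} Consider the symbol of order $2\eta$
\[
-H_VE_{s,r}+\tfrac12\dv V-\gamma-1+\langle\xi\rangle^{2\eta-2}\xi(V)^2 .
\]
Where the first alternative of Eq.~\eqref{eq:escape} holds, it is at least $s-\gamma-C(1+|r|)$ with $C$ independent of $s$. We choose $s$ to make this positive. Where the second alternative holds, the last term grows like $|\xi|^{2\eta}$ and dominates the others, which are $\mathcal{O}(\log|\xi|)$. The symbol is thus nonnegative outside a compact set that does not depend on $\theta$. The sharp G\aa rding inequality \cite[Theorem 18.1.14]{Hormander3} bounds the real part of the associated quadratic form from below by $-C\|v\|^2_{\eta-1/2}$. Adding this bound to Eq.~\eqref{eq:energy} gives
\begin{equation}\label{eq:garding}
(\re z+\gamma+1)\|v\|^2\leq\re(f,v)+\|Z_0v\|_{\eta-1}^2+C\|v\|_{-1/4}^2+C\kappa\|v\|_\eta^2 .
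\end{equation}

\emph{Step 4: the direction of the flow.} We solve $f=(z-P)v$ for $Z_0v$ and use Eq.~\eqref{eq:energy2}:
\begin{align*}
\|Z_0v\|_{\eta-1}^2&\leq C\Big(\|f\|^2+\langle z\rangle^2\|v\|_{-1/4}^2+\kappa^2\sum_k\|Z_kv\|_\eta^2\Big)\\
&\leq C\left(\|f\|^2+\langle z\rangle^2\|v\|_{-1/4}^2+\kappa\|v\|_{2\eta}^2\right).
\end{align*}
With Eqs.~\eqref{eq:small} and \eqref{eq:garding}, this gives $\|v\|^2\leq C\|f\|^2+C\langle z\rangle^2\|v\|^2_{-1/4}+C\kappa^{1/2}\|v\|^2$. The last term is absorbed when $\kappa$ is small. Equation~\eqref{eq:main} now follows from $\|v\|_{-1/4}\leq\|v\|^{1-1/(4n)}\|v\|_{-n}^{1/(4n)}$ and Young's inequality.

Finally, $P^\ast$ has the form \eqref{eq:P} with $-Z_0$ in place of $Z_0$ and with the same $B_0$ modulo $\OP^{-1+}$. Neither the argument above nor Eq.~\eqref{eq:kohn} depends on the sign of $Z_0$.
\end{proof}

Each argument below involves one value of $\gamma$ and finitely many values of $r$. We always fix $s$ large enough for all of them, and then take $\theta$ small.

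\section{Stochastic Stability of the Resonances}\label{sec:resonances}

We first define the resolvent $R_\theta(z)=(z-\LLL_\theta)^{-1}$. Let $\kappa>0$. Since (H2) is an open condition, H\"ormander's theorem \cite{Hormander} applies for small $\theta$: a distribution $u$ is smooth whenever $(z-\LLL_\theta)u$ or $(z-\LLL_\theta^\ast)u$ is. Together with the bound $\re(\LLL_\theta u,u)\leq C\|u\|^2$, this shows that $z-\LLL_\theta$ is invertible on $L^2$ for large $\re z$. The inverse is compact by Eq.~\eqref{eq:sub} with $s=r=0$ and $z=0$. The spectrum therefore consists of isolated eigenvalues of finite multiplicity, with smooth generalised eigenfunctions. Away from it, $z-\LLL_\theta$ is bijective on smooth functions and injective on distributions.

Now let $\kappa=0$. Then $P\in\OP^1$, and by Friedrichs' lemma smooth functions are dense, for the graph norm, in the domain $\{v\in L^2:Pv\in L^2\}$. The same is true of $P^\ast$. Hence Eq.~\eqref{eq:main} extends to these domains, and $z-P$ is Fredholm for $\re z\geq-\gamma$. For real $z\geq1$, interpolation between $\|Z_0v\|_{-1}\leq C\|v\|$ and $\|Z_0v\|_{-1/2}\leq Cz(\|f\|+\|v\|)$ turns Eq.~\eqref{eq:garding} into
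\[
z\|v\|^2\leq Cz^{4\eta}\left(\|f\|^2+\|v\|^2\right).
\]
The same holds for $P^\ast$. As $4\eta<1$, the operator $z-P$ is invertible for large $z$. By the analytic Fredholm theorem, $R_\theta(z)$ is meromorphic on $\HHH^{s,r}$ for $\re z>-\gamma$, with poles of finite rank.

For smooth $u$ and large $\re z$, the integral $\int_0^\infty e^{-zt}e^{t\LLL_\theta}u\,\dd t$ converges in a space $H^\ell\subset\HHH^{s,r}$, and so equals $R_\theta(z)u$. The continuation is thus independent of $s$, $r$ and $E$. The poles of $R_0$ are the \emph{Ruelle-Pollicott resonances}, and the rank of the residue is their multiplicity. For Axiom A flows this recovers the scalar case of \cite{Meddane}.

The perturbation $\LLL_\theta-\LLL_0$ has higher order than $\LLL_0$, so a Neumann series is not available. Following the scheme of \cite{KL,GL}, we let Proposition~\ref{prop:main} recover the two derivatives that are lost.

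\begin{proposition}\label{prop:pert}
Let $\re z>-\gamma$, with $z$ not a resonance, and let $M(z)$ be one plus the norm of $R_0(z)$ on $\HHH^{s,r-2}$. There is $c>0$, independent of $z$, such that if $|\theta|\langle z\rangle^8M(z)\leq c$, then $R_\theta(z)$ exists and has norm at most $C\langle z\rangle^8M(z)$ on $\HHH^{s,r}$.
\end{proposition}

\begin{proof}
Let $u$ be smooth and $f=(z-\LLL_\theta)u$. Then $u=R_0(z)[f+(\LLL_\theta-\LLL_0)u]$, so that
\[
\|u\|_{s,r-2}\leq M(z)\left(\|f\|_{s,r}+C|\theta|\,\|u\|_{s,r}\right).
\]
Equation~\eqref{eq:main} with $n=2$ reads $\|u\|_{s,r}\leq C\|f\|_{s,r}+C\langle z\rangle^8\|u\|_{s,r-2}$. For small $c$ the two inequalities give $\|u\|_{s,r}\leq C\langle z\rangle^8M(z)\|f\|_{s,r}$. If $\kappa>0$, this shows that $z$ is not an eigenvalue, and $R_\theta(z)$ extends to $\HHH^{s,r}$ by density. If $\kappa=0$, it shows that a Fredholm operator of index zero is injective.
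\end{proof}

In what follows, the eigenvalues of $\LLL_\theta$ for $\kappa=0$ are understood to be the poles of $R_\theta$.

\begin{theorem}\label{thm:res}
Assume (H1) and (H2).
\begin{itemize}
\item[(a)] A compact subset of $\mathbb{C}$ without resonances contains no eigenvalue of $\LLL_\theta$ for small $\theta$. For smooth $\Psi$ and $u$, the function $\theta\mapsto\langle\Psi,R_\theta(z)u\rangle$ is smooth at zero, uniformly for $z$ in this set.
\item[(b)] Let $\lambda$ be a resonance of multiplicity $a$, at which $R_0$ has a pole of order $J$. For small $\theta$, a closed disc centred at $\lambda$ and free of other resonances contains exactly $a$ eigenvalues of $\LLL_\theta$, counted with algebraic multiplicity. They lie within $C|\theta|^{1/J}$ of $\lambda$. If $a=1$, the eigenvalue is smooth at zero.
\end{itemize}
\end{theorem}

\begin{proof}
(a) By Proposition~\ref{prop:pert}, $R_\theta(z)$ is uniformly bounded on any finite family of spaces $\HHH^{s,r}$. The identity
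\begin{equation}\label{eq:resid}
R_\theta-R_{\theta'}=R_\theta(\LLL_\theta-\LLL_{\theta'})R_{\theta'}
\end{equation}
shows that $R_\theta:\HHH^{s,r}\to\HHH^{s,r-2}$ is Lipschitz in $\theta$. Using it again, we see that $R_\theta:\HHH^{s,r}\to\HHH^{s,r-4}$ is differentiable, with $\partial_\varepsilon R_\theta=R_\theta\LLL_1R_\theta$ and $\partial_\kappa R_\theta=R_\theta\LLL_2R_\theta$. By induction, for each $n$ there is $r_n$, independent of $s$, such that
\begin{equation}\label{eq:Cn}
\theta\mapsto R_\theta(z)\ \text{ is of class } C^n \text{ near zero, as a map into the bounded operators } \HHH^{s,r}\to\HHH^{s,r-r_n}.
\end{equation}

(b) Let $C_0$ be the first constant in Eq.~\eqref{eq:main}. By (a) we may assume that the disc has radius $\varrho<1/(2C_0)$. Let $\Pi^\lambda_\theta=\frac1{2\pi i}\oint R_\theta(z)\dd z$ be the associated spectral projector. Its rank is the dimension of $\Pi_\theta^\lambda C^\infty$, on whichever space it acts. We have
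\[
(\lambda-\LLL_\theta)^j\Pi^\lambda_\theta=\frac1{2\pi i}\oint(\lambda-z)^jR_\theta(z)\dd z,
\]
and this operator has norm at most $C\varrho^j$ on $\HHH^{s,r}$ and on $\HHH^{s,r-2}$. For $u$ in the range of $\Pi_\theta^\lambda$, we iterate Eq.~\eqref{eq:main} at $z=\lambda$:
\[
\|u\|_{s,r}\leq C_0^m\|(\lambda-\LLL_\theta)^mu\|_{s,r}+C\sum_{j<m}C_0^j\|(\lambda-\LLL_\theta)^ju\|_{s,r-2}.
\]
Letting $m\to\infty$ gives $\|u\|_{s,r}\leq C\|u\|_{s,r-2}$. By Eq.~\eqref{eq:resid}, we conclude that $\|(\Pi^\lambda_\theta-\Pi^\lambda_0)u\|_{s,r-2}\leq C|\theta|\|u\|_{s,r-2}$ for $u$ in the range of either projector. For small $\theta$, each projector is thus injective on the range of the other, and the ranks agree.

The bound on the eigenvalues follows from Proposition~\ref{prop:pert}, because $M(z)\leq C|z-\lambda|^{-J}$ in the disc. If $a=1$, choose smooth $\Psi$ and $u$ with $\langle\Psi,\Pi_0^\lambda u\rangle\neq0$. The eigenvalue equals $\langle\LLL_\theta^\ast\Psi,\Pi^\lambda_\theta u\rangle/\langle\Psi,\Pi^\lambda_\theta u\rangle$, which is smooth at zero by (a).
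\end{proof}

\section{Response of Expectation Values and Correlations}\label{sec:response}

We now assume (H3) and identify the stationary state. For smooth $\Psi$ and $u$, the function $\langle\Psi,R_0(z)u\rangle$ is the Laplace transform of the bounded function $t\mapsto\int(\Psi\circ\phi_t)u\,\dd\xx$. So there are no resonances with $\re z>0$. By (H3), and because Ces\`aro convergence implies Abel convergence,
\[
z\langle\Psi,R_0(z)u\rangle\to\langle\Psi,\rho_0\rangle\langle1,u\rangle\qquad\text{as }z\downarrow0 .
\]
Thus $0$ is a resonance of multiplicity one, $\rho_0\in\HHH^{s,r}$, and
\begin{equation}\label{eq:laurent}
R_0(z)=z^{-1}\Pi_0+S+\mathcal{O}(z),\qquad\Pi_0u=\langle1,u\rangle\rho_0,
\end{equation}
with $S$ bounded on $\HHH^{s,r}$.

By Theorem~\ref{thm:res}, $\LLL_\theta$ has a single, simple eigenvalue near $0$. Conservation of mass gives $\langle1,R_\theta(z)u\rangle=\langle1,u\rangle/z$. Hence this eigenvalue is $0$, and its projector is $\Pi_\theta u=\langle1,u\rangle\rho_\theta$, where $\rho_\theta=\lim_{z\downarrow0}zR_\theta(z)1$ is a probability measure. For $\kappa>0$ every stationary measure of Eq.~\eqref{eq:sde} is smooth, so $\rho_\theta$ is the only one. For $\kappa=0$ it is the long-time average, in the sense of Abel, of the volume transported by $\FF+\varepsilon\GG$.

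Let $D$ be a differential operator with smooth coefficients and let $\Psi$ be smooth. We define, for $t\geq0$,
\begin{equation}\label{eq:green}
u_\theta=(1-\Pi_\theta)D\rho_\theta,\qquad\GGG_\theta(t)=\langle e^{t\LLL_\theta^\ast}\Psi,u_\theta\rangle,\qquad\chi_\theta(z)=\langle\Psi,R_\theta(z)u_\theta\rangle .
\end{equation}
For $D=\LLL_1$ we have $\GGG_\theta(t)=\int\rho_\theta(\dd\xx)\,\GG\cdot\nabla e^{t\LLL_\theta^\ast}\Psi$. This is the Green function of \cite{SL} when $\kappa>0$, and Ruelle's when $\kappa=0$. A second order $D$ describes a change in the noise law. If $D$ is multiplication by $\Phi$, then $\GGG_\theta$ is the centred correlation of $\Psi$ and $\Phi$. In all cases the susceptibility $\chi_\theta$ is the Laplace transform of $\GGG_\theta$ for large $\re z$; for $\kappa=0$ this follows by approximating $u_\theta$ with smooth functions in $\HHH^{s,r}$.

Let $\Omega$ be an open disc or rectangle with no resonance on its boundary. Denote by $\lambda_j(\theta)$ the eigenvalues of $\LLL_\theta$ in $\Omega$, by $a_j$ their multiplicities and by $\Pi_{j,\theta}$ their projectors. The contribution of these modes to the response is
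\begin{equation}\label{eq:modal}
\GGG^\Omega_\theta(t)=\sum_j\sum_{k=0}^{a_j-1}\alpha_j^{(k)}(\theta)\frac{t^k}{k!}e^{\lambda_j(\theta)t},\qquad\alpha_j^{(k)}(\theta)=\langle\Psi,(\LLL_\theta-\lambda_j(\theta))^k\Pi_{j,\theta}u_\theta\rangle .
\end{equation}

\begin{theorem}\label{thm:resp}
Assume (H1)--(H3), and let $\Psi$ be any smooth observable.
\begin{itemize}
\item[(a)] The expectation value $\langle\Psi,\rho_\theta\rangle$ is smooth at zero and, for every $N$,
\begin{equation}\label{eq:series}
\langle\Psi,\rho_\theta\rangle=\sum_{n<N}\left\langle\Psi,\left[S(\varepsilon\LLL_1+\kappa\LLL_2)\right]^n\rho_0\right\rangle+\mathcal{O}(|\theta|^N).
\end{equation}
\item[(b)] If $D_1,\dots,D_n$ are differential operators and $z_1,\dots,z_n$ are not resonances, then the higher order susceptibility $\langle\Psi,R_\theta(z_1)D_1\cdots R_\theta(z_n)D_n\rho_\theta\rangle$ is smooth at zero, locally uniformly in the $z_i$.
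\item[(c)] For small $\theta$ there is a holomorphic function $h_\theta$ on $\Omega$ such that
\begin{equation}\label{eq:chi}
\chi_\theta(z)=\sum_j\sum_{k=0}^{a_j-1}\frac{\alpha_j^{(k)}(\theta)}{(z-\lambda_j(\theta))^{k+1}}+h_\theta(z).
\end{equation}
Both $h_\theta(z)$ and $\GGG_\theta^\Omega(t)$ are smooth at zero, locally uniformly in $z$ and $t$. So is the weight $\alpha_j^{(0)}(\theta)$ attached to each resonance of multiplicity one.
\end{itemize}
\end{theorem}

\begin{proof}
We have $\rho_\theta=\frac1{2\pi i}\oint R_\theta(z)1\,\dd z$ over a small circle about $0$. By \eqref{eq:Cn}, for any given $n$ and $r$, the map $\theta\mapsto\rho_\theta\in\HHH^{s,r}$ is $C^n$ near zero once $s$ is large. Composing with differential operators and further resolvents costs only finitely many derivatives. This proves (b) and the smoothness in (a).

Since $-\LLL_0\rho_\theta=(\varepsilon\LLL_1+\kappa\LLL_2)\rho_\theta$, the term of order $z^0$ in the identity $\rho_\theta=R_0(z)(z-\LLL_0)\rho_\theta$ reads
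\[
\rho_\theta=\rho_0+S(\varepsilon\LLL_1+\kappa\LLL_2)\rho_\theta .
\]
We iterate this $N$ times and use the boundedness of $\rho_\theta$ in $\HHH^{s,2N}$ to obtain Eq.~\eqref{eq:series}.

The sum in Eq.~\eqref{eq:chi} is the sum of the polar parts of $\chi_\theta$ in $\Omega$. By the residue theorem,
\[
h_\theta(z)=\frac1{2\pi i}\oint_{\partial\Omega}\frac{\chi_\theta(\zeta)}{\zeta-z}\dd\zeta,\qquad\GGG_\theta^\Omega(t)=\frac1{2\pi i}\oint_{\partial\Omega}e^{\zeta t}\chi_\theta(\zeta)\dd\zeta .
\]
On $\partial\Omega$, $\chi_\theta$ is smooth at zero by (a) and (b). For the last claim, take $t=0$ and let $\Omega$ be a small disc about the resonance.
\end{proof}

\begin{remark}
By (a), the limits of weak forcing and weak noise commute, and the error of the linear response approximation is $\mathcal{O}(\varepsilon^2)$ uniformly in small $\kappa$. The coefficient $\langle\Psi,S\LLL_2\rho_0\rangle$ of $\kappa$ is the analytic continuation to $z=0$ of
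\begin{equation}\label{eq:first}
\int_0^\infty e^{-zt}\int\rho_0(\dd\xx)\,\LLL_2^\ast(\Psi\circ\phi_t)(\xx)\,\dd t .
\end{equation}
According to the choice of $\Gamma_0$, this is the stationary form of the formula of \cite{Lucarini12} or of \cite{Abramov}. Likewise, differentiating $\langle\Psi,R_\theta(z)\Phi\rho_\theta\rangle$ justifies the resolvent formula for the response of correlations in \cite[Section 4]{SL}.
\end{remark}

\subsection{Spectral Decomposition of the Green Function}

To control $\GGG_\theta-\GGG_\theta^\Omega$ at all times we need information at high frequencies, which (H1)--(H3) do not provide. We impose it on the deterministic flow only:
\begin{itemize}
\item[(H4)] For some $\gamma\geq0$, the half-plane $\re z\geq-\gamma$ contains finitely many resonances. None of them, other than $0$, has real part $0$ or $-\gamma$. For some $\ell$, one has $\|R_0(z)\|_{H^\ell\to H^{-\ell}}\leq C|z|^\ell$ for all large $z$ in this half-plane.
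\end{itemize}
Suppose, for instance, that $|\langle\Psi\circ\phi_t,u\rangle-\langle\Psi,\rho_0\rangle\langle1,u\rangle|\leq m(t)\|\Psi\|_\ell\|u\|_\ell$. Taking Laplace transforms shows that (H4) holds with $\gamma=0$ if $m$ is integrable, and with any $\gamma<\gamma'$ if $m(t)=Ce^{-\gamma't}$. The latter is the case for contact Anosov flows \cite{Liverani}; see \cite{NZ} for an explicit strip with finitely many resonances. It is also the case for their products with a north-south flow on the circle, for which $\rho_0$ is singular. From now on we set $\varepsilon=0$ and use the subscript $\kappa$ for $\theta=(0,\kappa)$.

\begin{theorem}\label{thm:time}
Assume (H1)--(H4), and let $\Psi$ and $D$ be as in Eq.~\eqref{eq:green}.
\begin{itemize}
\item[(a)] There are bounded functions $\GGG^{(j)}$, with $\GGG^{(0)}=\GGG_0$, such that for every $N$ and small $\kappa$,
\[
\sup_{t\geq0}\Big|\GGG_\kappa(t)-\sum_{j<N}\kappa^j\GGG^{(j)}(t)\Big|\leq C_N\kappa^N .
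\]
\item[(b)] Let $\gamma>0$, and let $\Omega=\{-\gamma<\re z<1,\ |\im z|<\omega_\ast\}$ contain all the resonances with $\re z\geq-\gamma$. For every $N$, all small $\kappa\geq0$ and all $t\geq0$,
\[
\Big|\GGG_\kappa(t)-\sum_j\sum_{k=0}^{a_j-1}\alpha_j^{(k)}(\kappa)\frac{t^k}{k!}e^{\lambda_j(\kappa)t}\Big|\leq C_N\left(e^{-\gamma t}+\kappa^N\right).
\]
\end{itemize}
\end{theorem}

\begin{proof}
Fix $N\geq1$. This determines the values of $r$ that are needed, and then $s$, which we choose for the half-plane $\re z\geq-\gamma-1$.

\emph{Step 1: resolvent bounds.} Let $U$ be the half-plane $\re z\geq-\gamma$ with small discs about its resonances removed, and let $\HHH=\HHH^{s,r}$. For large $n$ we have $\|Au\|_{-n}\leq C\|u\|_{-\ell}$. So Eq.~\eqref{eq:main} and (H4) show that $R_0(z):H^{\ell'}\to\HHH$ is polynomially bounded on $U$, for some $\ell'$. By duality, so is $R_0(z)^\ast:\HHH'\to H^{-\ell'}$. Equation~\eqref{eq:main} for $P^\ast$, with a larger $n$, improves this to a polynomial bound on $\HHH'$. Hence $R_0(z)$ is polynomially bounded on $\HHH$. By Proposition~\ref{prop:pert} there is $b>0$ such that, for small $\kappa>0$,
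\begin{equation}\label{eq:poly}
\|R_\kappa(z)\|_{\HHH\to\HHH}\leq C\langle z\rangle^b\qquad\text{for }z\in U,\quad|z|\leq3\omega_\kappa,\quad\omega_\kappa:=\kappa^{-1/(2b)} .
\end{equation}
For $\kappa=0$ this bound holds on all of $U$.

\emph{Step 2: removing the jump at $t=0$.} Let $c=\gamma+1$ and $\Psi_j=(\LLL_\kappa^\ast+c)^j\Psi$. For an integer $n$, to be chosen last, define
\[
y_\kappa(t)=\GGG_\kappa(t)-e^{-ct}\sum_{j<n}\frac{t^j}{j!}\langle\Psi_j,u_\kappa\rangle\quad(t\geq0),\qquad y_\kappa(t)=0\quad(t<0).
\]
The subtracted term is $\mathcal{O}(e^{-\gamma t})$ and, by Theorem~\ref{thm:resp}(a), has an expansion in $\kappa$ that is uniform in $t$. It is thus enough to treat $y_\kappa$. This function is of class $C^{n-1}$ on $\R$. Iterating $(z+c)R_\kappa=1+(\LLL_\kappa+c)R_\kappa$ shows that its Laplace transform is
\[
\hat y_\kappa(z)=(z+c)^{-n}\langle\Psi_n,R_\kappa(z)u_\kappa\rangle .
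\]
In the region of Eq.~\eqref{eq:poly} we get $|\hat y_\kappa(z)|\leq C\langle z\rangle^{b-n}$. Since $\Pi_\kappa u_\kappa=0$, the function $\hat y_\kappa$ is holomorphic in the disc about $0$, and the bound extends to that disc.

\emph{Step 3: discarding high frequencies.} Equation~\eqref{eq:sub} with $s=0$ and $z=0$ gives $\|\rho_\kappa\|_{r+\delta}\leq C\kappa^{-2}\|\rho_\kappa\|_r$. Starting from $\|\rho_\kappa\|_{-d}\leq C$, we obtain $\|u_\kappa\|_{L^1}\leq C\kappa^{-Q}$ with $Q$ independent of $n$. The Markov semigroup contracts the supremum norm, and time derivatives can be placed on $\Psi$. Hence $y_\kappa$ and its first $n-1$ derivatives are bounded on $\R$ by $C\kappa^{-Q}$.

Take a Schwartz function $\varphi$ whose Fourier transform $\hat\varphi$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\varphi_\kappa(t)=\omega_\kappa\varphi(\omega_\kappa t)$. All moments of $\varphi$ of positive order vanish, so Taylor's formula gives $\sup|y_\kappa-\varphi_\kappa\ast y_\kappa|\leq C\kappa^{-Q}\omega_\kappa^{1-n}$. Applying Fourier inversion to $\varphi_\kappa\ast(e^{-\nu t}y_\kappa)$ and letting $\nu\downarrow0$, we also have
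\[
(\varphi_\kappa\ast y_\kappa)(t)=\frac1{2\pi}\int\hat\varphi(\omega/\omega_\kappa)\,e^{i\omega t}\,\hat y_\kappa(i\omega)\,\dd\omega .
\]
The range $|\omega|\geq\omega_\kappa$ contributes $\mathcal{O}(\omega_\kappa^{b+1-n})$. As $b$ and $Q$ do not depend on $n$, for large $n$ we obtain, uniformly in $t$,
\begin{equation}\label{eq:trunc}
y_\kappa(t)=\frac1{2\pi i}\int_{-i\omega_\kappa}^{i\omega_\kappa}e^{zt}\hat y_\kappa(z)\dd z+\mathcal{O}(\kappa^N).
\end{equation}
For $\kappa=0$ this holds exactly, with the integral taken over the whole imaginary axis. To see it, invert the Laplace transform and shift the line of integration using Step 1.

\emph{Step 4: conclusion.} Equation~\eqref{eq:resid} gives $R_\kappa=\sum_{j<N}\kappa^j(R_0\LLL_2)^jR_0+\kappa^N(R_0\LLL_2)^NR_\kappa$. We also expand $u_\kappa$ in $\HHH^{s,2N}$, and $\Psi_n$, which is a polynomial in $\kappa$. On the segment of Eq.~\eqref{eq:trunc} this yields
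\[
\hat y_\kappa(z)=\sum_{j<N}\kappa^j\hat y^{(j)}(z)+\mathcal{O}\big(\kappa^N\langle z\rangle^{(N+1)b-n}\big),
\]
where $\hat y^{(j)}(z)=\mathcal{O}(\langle z\rangle^{(N+1)b-n})$ on the whole imaginary axis. Near $z=0$ the expansion is obtained from that on a surrounding circle by Cauchy's formula. For large $n$ the remainder integrates to $\mathcal{O}(\kappa^N)$, and so do the $\hat y^{(j)}$ over $|\im z|\geq\omega_\kappa$. This proves (a). The coefficients do not depend on $N$, by uniqueness of asymptotic expansions.

For (b), move the segment in Eq.~\eqref{eq:trunc} to $\re z=-\gamma$. The new segment contributes $\mathcal{O}(e^{-\gamma t})$. The two horizontal sides, on which $|e^{zt}|\leq1$, contribute $\mathcal{O}(\omega_\kappa^{b-n})=\mathcal{O}(\kappa^N)$. By Eq.~\eqref{eq:poly}, the poles that are crossed lie in the discs about the nonzero resonances in $\Omega$. There $\hat y_\kappa-\chi_\kappa$ is holomorphic, so the residues add up to $\GGG_\kappa^\Omega(t)$.
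\end{proof}

The total multiplicity of the modes in (b) does not depend on $\kappa$, and no condition is placed on the projection of $\Psi$ onto the rest of the spectrum. The case $\kappa=0$, $D=\LLL_2$ of (b) also shows that the integral \eqref{eq:first} then converges absolutely at $z=0$.

\section{Divergence of the Weak-Noise Series}\label{sec:div}

For $\varepsilon=0$, Eq.~\eqref{eq:series} is an asymptotic series with coefficients $\rho^{(n)}=(S\LLL_2)^n\rho_0$. To decide whether it converges we adapt Dyson's argument of reversing the sign of the coupling \cite{Dyson}. A convergent series would define a stationary state for negative $\kappa$. As noted in \cite{DZ}, a change in the sign of $\kappa$ amounts to reversing the flow. The measure $\rho_0$ would then inherit the regularity of the physical measures of both directions of time.

\begin{theorem}\label{thm:div}
Assume (H1)--(H3), and suppose that $\rho_0$ does not have a $C^\infty$ density. Then, for all $\Psi$ in a residual subset of $C^\infty(\XXX)$, the series $\sum_n\kappa^n\langle\Psi,\rho^{(n)}\rangle$ diverges for every $\kappa\neq0$.
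\end{theorem}

\begin{proof}
Suppose that the set of $\Psi$ with positive radius of convergence is not meagre. Then, for some integer $L$, neither is the set of $\Psi$ with $\sup_nL^{-n}|\langle\Psi,\rho^{(n)}\rangle|<\infty$. By the Banach-Steinhaus theorem the distributions $L^{-n}\rho^{(n)}$ are equicontinuous, and hence bounded in some $H^{-\ell}$. So $\tilde\rho_\kappa=\sum_n\kappa^n\rho^{(n)}$ converges in $H^{-\ell}$ for $|\kappa|<1/L$.

Equation~\eqref{eq:laurent} gives $-\LLL_0S=1-\Pi_0$, and $\Pi_0\LLL_2=0$. Therefore $\LLL_0\rho^{(n)}=-\LLL_2\rho^{(n-1)}$, and $(\LLL_0+\kappa\LLL_2)\tilde\rho_\kappa=0$. For $\kappa=-\nu<0$ this reads
\[
(-\LLL_0+\nu\LLL_2)\tilde\rho_{-\nu}=0,
\]
which is the stationary Fokker-Planck equation for the drift $-\FF$ and the noise intensity $\nu$. This drift satisfies (H2), so $\tilde\rho_{-\nu}$ is smooth for small $\nu$. It also satisfies Eq.~\eqref{eq:escape} with $-E$ in place of $E$, so Proposition~\ref{prop:main} applies to it on $\HHH^{-s,r}$. Given $r$, we take $s$ and then $n$ large, and find for small $\nu$ that
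\[
\|\tilde\rho_{-\nu}\|_{-s,r}\leq C\|\tilde\rho_{-\nu}\|_{-s,r-n}\leq C\|\tilde\rho_{-\nu}\|_{-\ell}\leq C .
\]
Letting $\nu\to0$ gives $\rho_0\in\HHH^{-s,r}$. We already know that $\rho_0\in\HHH^{s,r}$.

Write $1=T_++T_-$, where $T_\pm\in\OP^0$ is microsupported in $\{\pm s\mu\geq-1/2\}$. On that set $e^{\mp sE}=\mathcal{O}(\langle\xi\rangle^{1/2})$, so $T_\pm A_{\mp s}\in\OP^1$. It follows that $T_\pm\rho_0=(T_\pm A_{\mp s})A_{\pm s}\rho_0\in H^{r-1}$. Since $r$ is arbitrary, $\rho_0$ is smooth, which is a contradiction.
\end{proof}

\begin{remark}
The theorem applies whenever the mean phase space contraction $-\langle\dv\FF,\rho_0\rangle$ is nonzero. Indeed, for a smooth invariant density $\rho$ and $\tau>0$ we have $0=\int\rho\,\FF\log(\rho+\tau)\,\dd\xx=-\int\rho^2(\rho+\tau)^{-1}\dv\FF\,\dd\xx$, and we may let $\tau\to0$. The hypothesis on $\rho_0$ cannot be dropped: if all the fields preserve the volume, then $\rho_\kappa=1$ for every $\kappa$.
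\end{remark}

\section{Conclusions}\label{sec:concl}

We have shown that, for Axiom A flows with strong transversality and a single attractor, the modal decomposition of the response proposed in \cite{SL} has a deterministic limit. The rates converge to the Ruelle-Pollicott resonances, and the modal contributions converge to those of Ruelle's Green function. The limits are the same for every noise law that satisfies H\"ormander's condition. The noise law and its interpretation enter through corrections that can be written to all orders in terms of the deterministic resolvent. For expectation values of dissipative systems these corrections form an asymptotic series that is generically divergent.

Three limitations remain. First, the phase space is compact and the flow is uniformly hyperbolic, so the Lorenz '63 model studied in \cite{LSMZ} is not covered. Second, Theorem~\ref{thm:time}(b) leaves an error that is smaller than any power of $\kappa$ but is not shown to decay in time. It gives no information on eigenvalues with imaginary part beyond a power of $1/\kappa$, and so does not imply a spectral gap uniform in the noise. Such a gap is known for contact Anosov flows with isotropic noise \cite{DZ}, and is conjectured for the kinetic Brownian motion in \cite{Drouot}. Third, Theorem~\ref{thm:div} concerns generic smooth observables. It does not decide whether the series can be summed for analytic systems and observables.

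\appendix

\section{Kohn's Estimate with a Small Parameter}\label{sec:kohn}

We prove Eq.~\eqref{eq:kohn} by Kohn's commutator method \cite{Kohn}, keeping track of $\kappa\in(0,1]$; related uniform inequalities appear in \cite{BedLiss}. All the operators below depend polynomially on $\theta$, so their bounds are uniform. Put $\mathcal{N}=\|Kv\|+\|v\|$ and $\mathcal{M}=\kappa^{-1/2}\mathcal{N}$. We claim that for every iterated commutator $Z$ of $Z_0,\dots,Z_p$ there is $\tau\in(0,1]$ such that
\begin{equation}\label{eq:claim}
\|Zv\|_{\tau-1}\leq C\mathcal{M}.
\end{equation}

From $\frac\kappa2\sum_k\|Z_kv\|^2=-\re(Kv,v)\leq\mathcal{N}^2$ we get the claim for $Z_1,\dots,Z_p$, with $\tau=1$. Writing $Z_0=-K+\frac\kappa2\sum_kZ_k^2$, we also get, for smooth $w$,
\begin{equation}\label{eq:dual}
|(Z_0v,w)|\leq C\mathcal{N}\Big(\|w\|+\kappa^{1/2}\sum_k\|Z_kw\|\Big).
\end{equation}
Take $w=\Lambda^{-1}Z_0v$. As $\Lambda^{-1}Z_0\in\OP^0$, we have $\|w\|\leq C\|v\|$ and $\|Z_kw\|\leq C(\|Z_kv\|+\|v\|)$. Hence $\|Z_0v\|^2_{-1/2}\leq C\mathcal{N}^2$, which is the claim for $Z_0$ with $\tau=1/2$.

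Suppose that Eq.~\eqref{eq:claim} holds for $Z$, which is skew-adjoint. We prove it for $[Z_j,Z]$ with the exponent $\sigma=\tau/4$. With $T=\Lambda^{2\sigma-2}[Z_j,Z]\in\OP^{2\sigma-1}$,
\[
\|[Z_j,Z]v\|_{\sigma-1}^2=([Z_j,Z]v,Tv)=(Z_jv,ZTv)-(T^\ast Zv,Z_jv)-(Zv,[Z_j,T]v).
\]
The last term is bounded by $C\|Zv\|_{2\sigma-1}\|v\|\leq C\mathcal{M}^2$. It remains to bound $(Z_jv,Xv)$ by $C\mathcal{M}^2$ for $X=ZT$ and $X=T^\ast Z$. Both operators belong to $\OP^{2\sigma}$ and satisfy
\[
\|Xv\|_{2\sigma}\leq C\left(\|Zv\|_{4\sigma-1}+\|v\|\right)\leq C\mathcal{M}.
\]
For $j\geq1$ the Cauchy-Schwarz inequality is enough. For $j=0$, note that $KX=XK+X_0+\kappa\sum_kX_kZ_k$ with $X_0,X_k\in\OP^{2\sigma}$. Thus $\|KXv\|_{-2\sigma}\leq C\mathcal{N}$, and
\[
\frac\kappa2\sum_k\|Z_kXv\|^2=-\re(KXv,Xv)\leq C\mathcal{N}\mathcal{M}.
\]
Equation~\eqref{eq:dual} with $w=Xv$ now gives $|(Z_0v,Xv)|\leq C\mathcal{M}^2$. This completes the induction.

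The map $Y\mapsto Y+\frac12\dv Y$ preserves brackets. By (H2) and compactness there are finitely many commutators $Z^{(i)}$ whose vector fields span every tangent space, uniformly for small $\theta$. Let $\delta$ be the smallest of their exponents. The elliptic estimate $\|v\|_\delta\leq C(\sum_i\|Z^{(i)}v\|_{\delta-1}+\|v\|)$ then yields Eq.~\eqref{eq:kohn}.

\end{document}
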